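\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\riquadro}[2]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\begin{center}\textbf{#1}\end{center}#2\smallskip\end{minipage}}\par\medskip}

\title{Transport equations for two congested populations:\\
global existence for arbitrary initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
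\maketitle

\begin{abstract}
\noindent We consider two populations that follow different desired velocities and share one pressure. The pressure either keeps the total density equal to one, or produces a linear diffusion of the total density. In both cases the flux is discontinuous for the Wasserstein distance.

\noindent We prove that global weak solutions exist for arbitrary initial data, on the torus and in bounded Lipschitz domains of dimension $n\ge2$, when the desired velocities are bounded and piecewise analytic. In particular, the Muskat problem with equal viscosities and no surface tension has a global weak solution for every measurable initial configuration.

\noindent The proof rests on a viscous scheme whose artificial flux does not vanish in the limit, but can be reproduced by fine mixing. The limit is regular on almost all of its mixing zone, where convex integration removes the artificial flux.
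\end{abstract}

\bigskip

In macroscopic models of crowds, each group of pedestrians is a density transported by a velocity that depends on the crowd itself. Piccoli and Rossi \cite{PR} proved existence, uniqueness and convergence of numerical schemes when this dependence is Lipschitz for the Wasserstein distance, for one population or several. They pointed out that this leaves aside velocities that feel the pointwise values of the density. For velocities that are only $L^1$-Lipschitz they showed that uniqueness can fail, and they asked about existence.

Congestion produces velocities that are stable only in strong norms. Take two groups, with densities $\rho_1,\rho_2$ and desired velocities $v_1,v_2$, that push each other through a common pressure:
\begin{equation}\label{e-sys}
\begin{cases}
\partial_t\rho_i+\nabla\cdot\Big(\rho_iv_i-\dfrac{\rho_i}{s}\nabla p\Big)=0,\qquad s=\rho_1+\rho_2,\\[2mm]
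\rho_i|_{t=0}=\rho_i^0,\qquad i=1,2,
\end{cases}
\end{equation}
with no flux through the walls. The system is closed by one of the two laws
\[
\text{(hard)}\quad s=1,\qquad\qquad\text{(soft)}\quad p=s .
\]
The hard law is the congestion model of \cite{MRS,DMMR} in a full room, with $p$ a Lagrange multiplier. The soft law gives the velocities $v_i-\nabla\log s$, that is, the cross-diffusion system with independent drifts studied in \cite{MP}.

Our goal is to prove global existence for \eqref{e-sys} with no smallness, regularity or ordering condition on the data. We work under the following hypotheses.

\riquadro{(H)}{
\begin{itemize}
\item $n\ge2$, and $\Omega$ is a bounded connected Lipschitz domain of $\R^n$ or a flat torus.
\item $v_1,v_2\in L^\infty(\Omega;\R^n)$ are real-analytic on an open set $\Omega'\subset\Omega$ of full measure.
\item $\rho_1^0,\rho_2^0\in L^2(\Omega)$ are non-negative. Their sum $s^0$ equals $1$ for the hard law, and is not identically zero for the soft law.
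\end{itemize}}

A \emph{global weak solution} consists of non-negative $\rho_i\in L^\infty_{loc}([0,\infty);L^2(\Omega))$ with $s>0$ a.e., and $p\in L^2_{loc}([0,\infty);H^1(\Omega))$, satisfying the chosen law and
\[
\int_0^\infty\!\!\int_\Omega\rho_i\,\partial_t\varphi+\Big(\rho_iv_i-\frac{\rho_i}{s}\nabla p\Big)\cdot\nabla\varphi\;dx\,dt+\int_\Omega\rho_i^0\,\varphi(0)\,dx=0
\]
for all $\varphi\in C_c^\infty([0,\infty)\times\overline\Omega)$. All no-flux problems below are understood in this way, and densities are identified with their representatives that are weakly continuous in time.

\begin{theorem}\label{t-main}
Assume {\bf (H)}, and fix either of the two laws. Then:
\begin{enumerate}
\item[(i)] \eqref{e-sys} has a global weak solution that is segregated, i.e. $\rho_1\rho_2=0$ a.e. on the set where $v_1\neq v_2$;
\item[(ii)] \eqref{e-sys} has a global weak solution with $\rho_i(t)\to\rho_i^0$ strongly in $L^2(\Omega)$ as $t\to0$.
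\end{enumerate}
If $\rho_1^0\rho_2^0\,(v_1-v_2)$ is not zero a.e., there are infinitely many solutions of each kind.
\end{theorem}

When $v_1=v_2$ the total density solves a closed equation and $\nabla p$ is compact; see \cite{GPS} for the existence theory with reaction terms. When $v_1\ne v_2$, oscillations of $\rho_1$ create oscillations of $\nabla p$ of the same size, and their product does not pass to the limit. Kim and M\'esz\'aros \cite{KM} built segregated solutions in dimension one for ordered drifts and data, with only conditional results in higher dimension. The one-dimensional problem has since been treated in \cite{MP,ES,Sk}; see \cite{EP} for non-uniqueness and a recent account. We know of no earlier global existence theorem for general data and $v_1\neq v_2$ in dimension $n\ge2$.

For the hard law and constant velocities, segregated solutions solve the incompressible porous media equation with two-valued density, that is, the Muskat problem. Convex integration \cite{DS} was first applied to this equation in \cite{CFG}. Sz\'ekelyhidi \cite{Sz} computed its relaxation, related it to the one of Otto \cite{Ot}, and showed that a relaxed solution that is continuous and strict in an open mixing zone gives weak solutions. The difficulty is to find such a relaxed solution. This was done for a flat interface in \cite{Sz} and, for short times, for regular interfaces in \cite{CCF,FS,CFM,CFGe}. Isett and Vicol \cite{IV} obtained global solutions from smooth data, but with no constraint on the range of the density. Theorem \ref{t-main} gives two-valued global solutions from every measurable configuration (Corollary \ref{c-muskat}).

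The new ingredient is a construction of regular relaxed solutions from arbitrary data. The relaxation allows an extra flux that ranges over a ball. We spend part of this freedom on a flux-limited diffusion in the sense of \cite{Ro}. It gives compactness and, by a De Giorgi argument similar to the one in \cite{Si}, a small oscillation around almost every mixed point. We spend another part on a linear viscosity, which the solution itself switches on where its oscillation is small. The central estimate, Proposition \ref{p-flux}, shows that this viscosity never pushes the flux out of the ball.

\begin{remark}
The solutions are obtained by convex integration. We do not claim that they are limits of the vanishing viscosity or minimizing movement approximations. Nonlinear laws $p=P(s)$ are not covered, for a reason given in Section \ref{s-fine}.
\end{remark}

The paper is organized as follows. Section \ref{s-prelim} collects estimates for the pressure and defines relaxed solutions. Section \ref{s-scheme}, which is the core of the paper, introduces the scheme and proves that it converges to a regular relaxed solution. In Section \ref{s-exact} we pass to exact solutions and prove Theorem \ref{t-main}. Section \ref{s-appl} gives applications, and Section \ref{s-fine} compares the problem with the Wasserstein theory.

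\section{Transport equation and pressure}\label{s-prelim}

It is enough to build solutions on $Q=(0,1)\times\Omega$, since the state at $t=1$ again satisfies {\bf (H)}. We write $z=(t,x)$, and we set $\sigma=0$ for the hard law and $\sigma=1$ for the soft law. The main unknown is the fraction $\theta=\rho_1/s$. We also use
\[
\Theta=\theta(1-\theta),\qquad w=v_1-v_2,\qquad \cO=(0,1)\times\{x\in\Omega':\ w(x)\neq0\}.
\]
The set $\cO$ is open, and $w=0$ a.e. outside it. We fix the exponent $q=4(n+2)$ and denote the mean over a set $E$ by $\av{\cdot}_E$. A cylinder of radius $r$ is a set $C_r=(t_1-r^2,t_1)\times B_r$, with $B_r$ a ball of radius $r$.

We recall the De Giorgi--Nash estimates, see \cite{AS}, \cite[Ch.~III]{LSU}, \cite[Ch.~VI]{Li}. Let $\mathsf A$ be a measurable, bounded, uniformly elliptic matrix on $C_1$. A non-negative weak subsolution of $\partial_tg=\nabla\cdot(\mathsf A\nabla g+F)+f$ satisfies
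\begin{equation}\label{e-DG}
\sup_{C_{1/2}}g\le C\big(\|g\|_{L^2(C_1)}+\|F\|_{L^q(C_1)}+\|f\|_{L^{q/2}(C_1)}\big),
\end{equation}
where the two cylinders have the same top center and $C$ depends only on $n$ and the ellipticity constants. For weak solutions of any sign, the right-hand side also bounds a H\"older norm of $g$ in $C_{1/2}$.

\subsection{Estimates for the pressure}

Let $\theta:Q\to[0,1]$ be measurable. Adding the two equations in \eqref{e-sys} gives the no-flux problem
\begin{equation}\label{e-s}
\partial_ts+\nabla\cdot U=0,\qquad U=s(v_2+\theta w)-\nabla p,\qquad s(0)=s^0 .
\end{equation}
For the hard law this is a Neumann problem for $p(t)$. For the soft law it is a linear parabolic equation for $s=p$, which preserves positivity and mass. In both cases $\theta$ determines $s$, $\nabla p$ and $U$ uniquely.

\begin{proposition}\label{p-pressure}
The following properties hold, with constants that do not depend on $\theta$.
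\begin{enumerate}
\item[(a)] $s$ is bounded in $C([0,1];L^2(\Omega))$, and $\nabla p$, $U$ are bounded in $L^2(Q)$. If $\theta_kw\to\theta w$ in measure, the corresponding $s_k,\nabla p_k,U_k$ converge to $s,\nabla p,U$ in $L^2(Q)$.
\item[(b)] Let $K\subset Q$ be compact. Then $1/C\le s\le C$ on $K$, and $\nabla s$, $U$ are bounded in $L^{2q}(K)$. For every cylinder $C_r\subset K$,
\begin{equation}\label{e-bmo}
\operatorname{osc}_{C_r}s\le Cr^{1/2},\qquad \big\langle\,|U-\av{U(t)}_{B_r}|^q\,\big\rangle_{C_r}\le C.
\end{equation}
\item[(c)] If $s\theta$ is weakly continuous in time and $\theta$ is H\"older continuous in an open subset of $\cO$, then $\nabla p$ is continuous in that subset.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $b=v_2+\theta w$, which is bounded independently of $\theta$. For the hard law, $\nabla p(t)$ is the $L^2$ projection of $b(t)$ on gradients, and (a) is clear. For the soft law, (a) follows from the energy estimate for $s$ and from
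\[
\tfrac{d}{dt}\|s_k-s\|_{L^2}^2+\|\nabla(s_k-s)\|^2_{L^2}\le C\|s_k-s\|^2_{L^2}+C\|s(b_k-b)\|_{L^2}^2 .
\]

We prove (b). For the soft law, the upper bound on $s$ is the local boundedness theorem of \cite{AS}. By (a), a fixed compact subset of $\Omega$ carries half of the mass at all times, so the Harnack inequality of \cite{AS} gives the lower bound. Thus, for both laws,
\[
\sigma\partial_tp-\Delta p=-\nabla\cdot(sb)
\]
with $sb$ bounded near $K$. Cut off $sb$ outside a neighborhood of $K$ and convolve the right-hand side with the fundamental solution. The result differs from $p$ by a function that is harmonic at each time, or caloric, near $K$, and whose gradient is bounded on $K$ by (a). The gradient of the convolution is a Calder\'on--Zygmund operator applied to a bounded function with compact support. The operator is elliptic on each time slice if $\sigma=0$, and parabolic if $\sigma=1$. This gradient is therefore bounded in $L^{2q}$ and in the corresponding $BMO$ space \cite[Ch.~I and IV]{St}. The John--Nirenberg inequality gives the second estimate in \eqref{e-bmo}. For $\sigma=1$, the convolution of a bounded function with the gradient of the heat kernel is parabolically H\"older of every exponent less than one, which gives the first.

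Finally, (c) follows from the interior Schauder estimates for right-hand sides in divergence form. For the hard law they bound $\nabla p(t)$ locally in $C^\alpha$, uniformly in $t$, and $\nabla p$ is weakly continuous in time because $\theta$ is.
\end{proof}

\subsection{Relaxed solutions}

\begin{definition}
A \emph{relaxed solution} is a pair of measurable functions $\theta:Q\to[0,1]$ and $m\in L^2(Q;\R^n)$ such that, with $s,p,U$ given by \eqref{e-s}, the density $\rho=s\theta$ solves the no-flux problem
\begin{equation}\label{e-rel}
\partial_t\rho+\nabla\cdot J=0,\qquad J=\rho v_1-\theta\nabla p-m=\theta U+s\Theta w-m,\qquad\rho(0)=\rho_1^0 .
\end{equation}
\end{definition}

If $m=0$, then $\rho_1=\rho$ and $\rho_2=s-\rho$ solve \eqref{e-sys}. The defects $m$ that can be produced by oscillations are described by the open ball with diameter $[0,w]$,
\[
\cB(w)=\{\beta\in\R^n:\ |\beta-w/2|<|w|/2\}.
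\]
In the planar incompressible case this is the ball found in \cite{Sz}. Notice that $c\,\cB(w)\subset c'\cB(w)$ for $0<c\le c'$.

\section{A viscous scheme with bounded artificial flux}\label{s-scheme}

In this section we prove the following result.

\begin{theorem}\label{t-relaxed}
Assume {\bf (H)}, and let $\gamma:(0,1)\to(0,1]$ be continuous. There are a relaxed solution $(\theta,m)$ and an open set $\cM\subset\cO$ such that:
\begin{enumerate}
\item[(a)] in $\cM$, the functions $\theta,\nabla p,m$ are continuous, $0<\theta<1$, and $m\in\gamma(t)^2s\Theta\,\cB(w)$;
\item[(b)] a.e. outside $\cM$, we have $\Theta w=0$ and $m=0$;
\item[(c)] $\rho(t)\to\rho_1^0$ in $L^2(\Omega)$ as $t\to0$.
\end{enumerate}
\end{theorem}

\subsection{Definition of the scheme}

Let $\T$ be a flat torus containing $\overline\Omega$, or $\T=\Omega$ in the periodic case. Functions on $\Omega$ are extended by zero to $\T$.

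We first fix a function $h$, positive on $\cO$ and zero elsewhere, such that $\omega=hw$ and $|\omega|$ are smooth on $\R\times\T$ and
\begin{equation}\label{e-h}
|\omega|\le1,\qquad h\le\gamma^2s\quad\text{for every solution $s$ of \eqref{e-s}}.
\end{equation}
By Proposition \ref{p-pressure}(b), a series of bump functions supported in $\cO$, with rapidly decreasing coefficients, has these properties.

Next, let $\lambda$ be a continuous function, positive on $\cO$, with $0\le\lambda\le\min\{\frac12,\operatorname{dist}(\cdot,\cO^c)\}$. It will be chosen in Proposition \ref{p-flux}. For a continuous $\theta:[0,1]\times\T\to[0,1]$ we define the \emph{flatness scale}
\[
\ell[\theta](z)=\frac12\inf_{z',z''}\Big\{|z-z'|+|z-z''|+\big(\lambda\Theta(z')-|\theta(z')-\theta(z'')|\big)_+\Big\}.
\]
It is $1$-Lipschitz in $z$ and depends continuously on $\theta$ in the uniform norm. Taking $z'=z$ shows that
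\begin{equation}\label{e-ell1}
\ell[\theta]\le\lambda\Theta,\qquad |\theta(z'')-\theta(z)|\le\lambda\Theta(z)\quad\text{if }|z''-z|\le\ell[\theta](z).
\end{equation}
Conversely, if $\lambda\Theta\ge2c$ and $\operatorname{osc}\theta\le c$ on the ball of center $z$ and radius $r$, then
\begin{equation}\label{e-ell2}
\ell[\theta](z)\ge\tfrac12\min\{r,c\}.
\end{equation}
Finally we set $a(\xi)=\xi/\sqrt{1+|\xi|^2}$, so that
\[
|a|\le1,\qquad a(\xi)\cdot\xi\ge(|\xi|-1)_+,\qquad 0\le Da(\xi)\le(1+|\xi|^2)^{-1/2}\,\mathrm{Id}.
\]

\riquadro{SCHEME\\ Flux-limited diffusion with adaptive viscosity}{
\textbf{INITIALIZATION:} Fix $\delta\in(0,\frac12)$ and a smooth kernel $\phi_\delta\ge0$ of unit mass, supported in $\{t>0,\ |z|<\delta\}$.

\medskip
\textbf{STEP 1:} Given $\hat\theta\in C([0,1]\times\T;[0,1])$, compute $s,U$ from \eqref{e-s} with $\theta=\hat\theta$. For $t<0$, extend $s$ by $s^0$, and extend $U$, $sw$, $\ell[\hat\theta]$ by zero. Set
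\[
s^\delta=\delta+s*\phi_\delta,\qquad U^\delta=U*\phi_\delta,\qquad W^\delta=(sw)*\phi_\delta-\tfrac12\omega,
\]
\[
\ell^\delta=(\ell[\hat\theta]-2\delta)_+*\phi_\delta,\qquad\nu=(\ell^\delta)^2 .
\]

\textbf{STEP 2:} Solve on $[0,1]\times\T$, with initial datum $(\rho_1^0*\phi_\delta)/s^\delta(0)$,
\begin{equation}\label{e-scheme}
s^\delta\partial_t\theta+U^\delta\cdot\nabla\theta=\nabla\cdot\cF,\qquad
\cF=(\nu+\delta)\nabla\theta+\tfrac14\Theta|\omega|\,a(\nabla\theta)-\Theta W^\delta .
\end{equation}

\textbf{STOP:} at a fixed point $\theta=\hat\theta$, which is denoted by $\theta^\delta$.}

The no-flux condition gives $\partial_ts^\delta+\nabla\cdot U^\delta=0$ on $[0,1]\times\T$. Hence the left-hand side of \eqref{e-scheme} equals $\partial_t(s^\delta\theta)+\nabla\cdot(\theta U^\delta)$. We also have
\begin{equation}\label{e-ell3}
\ell[\hat\theta]-3\delta\le\ell^\delta\le(\ell[\hat\theta]-\delta)_+ ,
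\end{equation}
and $\ell^\delta$ is $1$-Lipschitz.

\begin{proposition}
For every $\delta$ and $\lambda$, the scheme has a smooth fixed point $\theta^\delta$ with values in $[0,1]$.
\end{proposition}

\begin{proof}
For fixed $\delta$, the coefficients of Step 1 are bounded in every $C^k$, and $s^\delta\ge\delta$. They depend continuously on $\hat\theta$ by Proposition \ref{p-pressure}(a). Modify $\Theta$ outside $[0,1]$ so that it is larger than $-\delta$ and bounded with all its derivatives. After division by $s^\delta$, \eqref{e-scheme} is a uniformly parabolic quasilinear equation, with smooth structure, principal part in divergence form, and linear growth in $\nabla\theta$. Such an equation has a unique smooth solution, with $C^2$ bounds that depend only on the bounds for the structure and the datum \cite[Ch.~V]{LSU}. The constants $0$ and $1$ are solutions, so $0\le\theta\le1$ by comparison. The map $\hat\theta\mapsto\theta$ is thus compact and continuous, and Schauder's fixed point theorem applies.
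\end{proof}

\subsection{Bound on the viscous flux}

The flux-limited term in \eqref{e-scheme} is bounded by construction. We now prove that the same is true of the adaptive viscosity.

\begin{proposition}\label{p-flux}
The function $\lambda$ can be chosen, independently of $\delta$, so that every fixed point satisfies
\begin{equation}\label{e-flux}
\nu|\nabla\theta^\delta|\le\tfrac18\Theta^\delta|\omega|\qquad\text{on }[0,1]\times\T .
\end{equation}
\end{proposition}

\begin{proof}
We omit the index $\delta$ from $\theta,s,U,W$. By \eqref{e-ell1} and \eqref{e-ell3}, we have $\lambda\Theta\ge\delta$ on the support of $\nu$. The ratio $\nu|\nabla\theta|/(\Theta|\omega|)$, set equal to zero where $\nu=0$, is therefore continuous with compact support in $\cO$. Suppose that its maximum exceeds $1/8$ and is attained at $z_0=(t_0,x_0)$.

We prove that for each compact $K\subset\cO$ there is $\lambda_K>0$, independent of $\delta$ and $\lambda$, such that $z_0\in K$ implies $\lambda(z_0)>\lambda_K$. This suffices: take an exhaustion $K_j$ of $\cO$, and choose $\lambda\le\lambda_{K_j}$ on $K_j\setminus K_{j-1}$.

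So let $z_0\in K$, and suppose that $\eps=\sqrt{\lambda(z_0)}$ is small. In this proof the constants depend on $K$, but not on $\delta$ or $\lambda$. Since $\delta\le\eps^2$, the estimates of Proposition \ref{p-pressure}(b) hold for the mollified functions on a fixed neighborhood of $K$. There we also have $|\omega|\ge1/C$, $|\nabla\omega|+|W|\le C$ and $\|\nabla W\|_{L^q}\le C$.

\smallskip
\emph{Scales.} Put
\[
\ell_0=\ell^\delta(z_0),\quad\nu_0=\ell_0^2,\quad\mu=\nu_0+\delta,\quad R=\eps\nu_0,\quad\Theta_0=\Theta(z_0),\quad\Gamma=|\nabla\theta(z_0)| .
\]
Then $\ell_0\le\eps^2$, $R/\mu\le\eps$, and $R^2\le R^2/\mu\le R\le\eps^5$. Let $B$ be the space-time ball of center $z_0$ and radius $\ell_0/2$. In $B$, the function $\nu$ is comparable to $\nu_0$ and $|\nabla\nu|\le3\ell_0$. By \eqref{e-ell1} we have $|\theta-\theta(z_0)|\le\eps^2\Theta_0$ in $B$, so $\Theta$ is comparable to $\Theta_0$. The choice of $z_0$ now gives
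\begin{equation}\label{e-max}
|\nabla\theta|\le C\Gamma\ \text{ in }B,\qquad\Theta_0\le C\nu_0\Gamma .
\end{equation}

\smallskip
\emph{Moving frame.} The velocity $u=U/s$ need not be bounded, so we follow its local mean, as in \cite{CV}. It satisfies the second estimate in \eqref{e-bmo}. Indeed, if $s_1$ is a value of $s$ in a cylinder $C_r$, then
\[
|u-\av{U(t)}_{B_r}/s_1|\le C|U-\av{U(t)}_{B_r}|+Cr^{1/2}|\av{U(t)}_{B_r}|,
\]
and the $L^q$ mean of the last term is at most $Cr^{1/2}r^{-(n+2)/q}=Cr^{1/4}$.

For $t\in I=[t_0-R^2/\mu,t_0]$, let $\bar x(t)$ solve $\bar x'=\av{u(t)}_{B_R(\bar x)}$ with $\bar x(t_0)=x_0$. By H\"older's inequality, in a time interval of length $\tau$ this curve moves by at most $CR^{-n/q}\tau^{1-1/q}$. For $\tau\le R$ this is at most $CR^{3/4}\le C\ell_0^{3/2}$. Hence the tube $\{t\in I,\ |x-\bar x(t)|\le R\}$ lies in $B$. For $\tau=R^2$ the displacement is at most $CR^{7/4}\le R$. Hence the tube is covered by at most $2/\mu$ cylinders of radius $2R$, each of which contains its whole section during a time $R^2$. It follows that the $L^q$ mean of $u-\bar x'$ on the tube is at most $C$. The tube has measure at least $R^{n+2}/C$, so the $L^q$ means of $R|\nabla s|$ and $R|\nabla W|$ on it are at most $CR^{3/4}\le C\eps$.

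\smallskip
\emph{Rescaled equation.} For $(\tau,y)\in[-1,0]\times B_1$ define
\[
f(\tau,y)=\frac{\theta(t,\bar x(t)+Ry)-\theta(z_0)}{R\Gamma},\qquad t=t_0+\frac{R^2}{\mu}\tau .
\]
By \eqref{e-max},
\[
|f|\le C\eps,\qquad|\nabla_y f|\le C,\qquad|\nabla_y f(0,0)|=1,\qquad|\cF|\le C\mu\Gamma .
\]
Equation \eqref{e-scheme} becomes
\begin{equation}\label{e-f}
\partial_\tau f=\nabla_y\cdot\big(\alpha\nabla_yf+\beta\,a(\Gamma\nabla_yf)-V\big)+S,
\end{equation}
where
\[
\alpha=\frac{\nu+\delta}{\mu s},\qquad\beta=\frac{\Theta|\omega|}{4\mu\Gamma s},\qquad V=\frac{\Theta W}{\mu\Gamma s},\qquad
S=\frac{\cF}{\mu\Gamma}\cdot\frac{R\nabla s}{s^2}-\frac R\mu(u-\bar x')\cdot\nabla_yf .
\]
We have $1/C\le\alpha\le C$, $0\le\beta\le C$ and $|V|\le C$. The $y$-gradients of $\alpha,\beta,V$ are bounded by $C(R/\mu+R|\nabla s|+R|\nabla W|)$, again by \eqref{e-max}. Thus, on $[-1,0]\times B_1$,
\begin{equation}\label{e-small}
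\|\nabla_y\alpha\|_{L^q}+\|\nabla_y\beta\|_{L^q}+\|\nabla_yV\|_{L^q}+\|S\|_{L^q}\le C\eps .
\end{equation}

\smallskip
\emph{Conclusion.} From now on, $\nabla=\nabla_y$. Multiply \eqref{e-f} by $f\chi^2$, where $\chi$ is a cutoff vanishing near the parabolic boundary, and integrate by parts the terms with $\alpha$ and $\beta$. Since $a(\Gamma\nabla f)\cdot\nabla f\ge0$ and all remaining terms contain a factor $f$, we get
\begin{equation}\label{e-cacc}
\|\nabla f\|^2_{L^2(C_{1/2})}\le C\eps .
\end{equation}
Let $e=\nabla f(0,0)$ and $g=e\cdot\nabla f$. Differentiating \eqref{e-f} gives $\partial_\tau g=\nabla\cdot(\mathsf A\nabla g+F)$, with
\[
\mathsf A=\alpha\,\mathrm{Id}+\beta\Gamma\,Da(\Gamma\nabla f),\qquad F=\partial_e\alpha\,\nabla f+\partial_e\beta\;a(\Gamma\nabla f)-\partial_eV+Se .
\]
By \eqref{e-small}, $\|F\|_{L^q}\le C\eps$. Where $g\ge1/2$ we have $\Gamma|Da(\Gamma\nabla f)|\le1/|\nabla f|\le2$. So $\mathsf A$ is bounded and uniformly elliptic on this set, whatever the value of $\Gamma$. Let $\Psi(g)=(g-\frac12)_+^2$. By Young's inequality,
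\[
\partial_\tau\Psi(g)\le\nabla\cdot\big(\mathsf A\nabla\Psi(g)+\Psi'(g)F\big)+C|F|^2,
\]
and here $\mathsf A$ may be replaced by the identity where $g<1/2$. Since $g$ is bounded, \eqref{e-DG} and \eqref{e-cacc} give
\[
\tfrac14=\Psi(g(0,0))\le C\sqrt\eps .
\]
This is false if $\eps$ is small, which proves the claim.
\end{proof}

We fix such a $\lambda$. The artificial flux of the scheme,
\[
m^\delta=\tfrac12\Theta^\delta\omega+\tfrac14\Theta^\delta|\omega|\,a(\nabla\theta^\delta)+\nu\nabla\theta^\delta,
\]
then satisfies
\begin{equation}\label{e-ball}
|m^\delta-\tfrac12\Theta^\delta\omega|\le\tfrac38\Theta^\delta|\omega| .
\end{equation}
With $\rho^\delta=s^\delta\theta^\delta$, equation \eqref{e-scheme} reads
\begin{equation}\label{e-cons}
\partial_t\rho^\delta+\nabla\cdot\big(\theta^\delta U^\delta+\Theta^\delta\,(sw)*\phi_\delta-m^\delta\big)=\delta\Delta\theta^\delta .
\end{equation}

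\subsection{Convergence of the scheme}

The remaining estimates all come from one entropy inequality.

\begin{lemma}\label{l-entropy}
Let $\eta\in C^{1,1}([0,1])$ be convex, with $\eta(0)=\eta'(0)=0$, and let $\chi\ge0$ be smooth. Then, with $\eta,\eta',\eta''$ evaluated at $\theta^\delta$,
\begin{equation}\label{e-entropy}
\begin{split}
\frac d{dt}\int s^\delta\eta\chi&+\frac14\int\chi\,\Theta^\delta|\omega|\,\eta''|\nabla\theta^\delta|\\
&\le\int\chi\eta''+\int\eta'\Big(s^\delta|\partial_t\chi|+(1+|U^\delta|+2|W^\delta|)|\nabla\chi|+\chi|\nabla\cdot W^\delta|+\delta|\Delta\chi|\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $\delta$ from $\theta,s,U,W$. Put $D=\nu\nabla\theta+\frac14\Theta|\omega|a(\nabla\theta)$ and $G(\theta)=\int_0^\theta\eta''(k)k(1-k)\,dk$. Multiplying \eqref{e-scheme} by $\eta'\chi$ gives
\begin{align*}
\frac d{dt}\int s\eta\chi+\int\chi\eta''(D+\delta\nabla\theta)\cdot\nabla\theta
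&=\int\eta\,(s\partial_t\chi+U\cdot\nabla\chi+\delta\Delta\chi)\\
&\quad+\int\eta'(\Theta W-D)\cdot\nabla\chi-\int G\,\nabla\cdot(\chi W).
\end{align*}
Now use $D\cdot\nabla\theta\ge\frac14\Theta|\omega|(|\nabla\theta|-1)$, the bound $|D|\le1$ given by \eqref{e-flux}, and $0\le\eta,G\le\eta'$.
\end{proof}

\begin{proposition}\label{p-conv}
Along a sequence $\delta\to0$, we have $\theta^\delta\to\theta$ a.e. in $\cO$, $U^\delta\to U$ in $L^q_{loc}(Q)$, and $m^\delta\rightharpoonup m$ weakly$^*$, where $(\theta,m)$ is a relaxed solution. Moreover
\begin{equation}\label{e-ball2}
|m-\tfrac12\Theta\omega|\le\tfrac38\Theta|\omega|\quad\text{a.e.},
\end{equation}
and $\rho(t)\to\rho_1^0$ in $L^2(\Omega)$ as $t\to0$.
\end{proposition}

\begin{proof}
Take $\eta=\theta^2/2$ and $\chi\in C_c^\infty(\cO)$ in \eqref{e-entropy}. This bounds the spatial gradient of $(\theta^\delta)^2/2-(\theta^\delta)^3/3$ in $L^1_{loc}(\cO)$. The function $\theta^2/2-\theta^3/3$ has a uniformly continuous inverse on $[0,1]$, and the $s^\delta$ are locally equicontinuous. So the spatial translations of $\rho^\delta$ are equicontinuous in $L^1_{loc}(\cO)$. By \eqref{e-cons}, $\partial_t\rho^\delta$ is bounded in $L^2(0,1;H^{-2}(\T))$. Hence $\rho^\delta$ is precompact in $L^1_{loc}(\cO)$. The $s^\delta$ are precompact and locally bounded below. Along a sequence, therefore, $\theta^\delta\rightharpoonup\theta$ and $m^\delta\rightharpoonup m$ weakly$^*$, and $\theta^\delta\to\theta$ a.e. in $\cO$.

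In particular $\theta^\delta w\to\theta w$ a.e. in $Q$. By Proposition \ref{p-pressure}(a), $s^\delta$, $U^\delta$ and $(sw)*\phi_\delta$ converge in $L^2$ to the functions $s$, $U$ and $sw$ associated with $\theta$, extended by zero. Interpolation with Proposition \ref{p-pressure}(b) gives the convergence in $L^q_{loc}$. We can now pass to the limit in \eqref{e-ball} and \eqref{e-cons}, because $w$ and $\omega$ vanish a.e. outside $\cO$. The limit density and flux vanish outside $\Omega$, so we obtain \eqref{e-rel} with its no-flux condition.

It remains to study the initial time. Let $\chi\in C_c^\infty(\Omega')$ with $0\le\chi\le1$. The functions $U^\delta$, $W^\delta$, $\nabla W^\delta$ are bounded in $L^2((0,1)\times\operatorname{supp}\chi)$ for small $\delta$. So \eqref{e-entropy} with $\eta=\theta^2/2$ shows that $\int\chi s^\delta(\theta^\delta)^2$ exceeds its initial value by at most $C\sqrt t$. For smooth $\psi=\psi(x)$, the integrals $\int\chi\psi\rho^\delta$ and $\int\chi\psi^2s^\delta$ vary by at most $C_\psi\sqrt t$. Thus
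\[
\|\chi(\rho^\delta-\psi s^\delta)(t)\|_{L^1}^2\le C\int\chi s^\delta(\theta^\delta-\psi)^2(t)\le C\int\chi s^\delta(\theta^\delta-\psi)^2(0)+C_\psi\sqrt t .
\]
The functions $\rho^\delta(t)$ and $s^\delta(t)$ converge weakly for every $t$, by the bounds on their time derivatives. Let $\theta^0=\rho_1^0/s^0$, set equal to zero where $s^0=0$. Letting $\delta\to0$ gives
\[
\|\chi(\rho-\psi s)(t)\|_{L^1}^2\le C\int s^0(\theta^0-\psi)^2+C_\psi\sqrt t .
\]
Let $t\to0$, and then let $\psi$ approach $\theta^0$. We get $\rho(t)\to\rho_1^0$ in $L^1_{loc}(\Omega')$. The convergence holds in $L^2(\Omega)$ because $0\le\rho\le s$ and $s(t)\to s^0$ in $L^2(\Omega)$.
\end{proof}

\subsection{Regularity of the limit}

We now show that the adaptive viscosity is switched on around almost every mixed point.

\begin{proposition}\label{p-flat}
For a.e. $z_0\in\cO$ with $0<\theta(z_0)<1$, there are a neighborhood of $z_0$ and a constant $c>0$ such that $\ell^\delta\ge c$ in this neighborhood for all small $\delta$ in the sequence.
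\end{proposition}

\begin{proof}
Let $z_0$ be a Lebesgue point of $\theta$ and of $|U|^q$, with $\theta_0=\theta(z_0)\in(0,1)$. Put $\eps=\lambda(z_0)\theta_0(1-\theta_0)/16$. By \eqref{e-ell2} and \eqref{e-ell3}, it suffices to prove that $|\theta^\delta-\theta_0|\le\eps$ in a fixed neighborhood of $z_0$ for small $\delta$. We prove the upper bound. The lower bound follows by applying it to $1-\theta^\delta$, which solves \eqref{e-scheme} with $-W^\delta$ in place of $W^\delta$.

For small $r$, use the variables $(z-z_0)/r$. In these variables define
\[
Q_j=(-r_j,r_j)\times B_{r_j},\quad r_j=\tfrac12(1+2^{-j}),\quad k_j=\theta_0+\eps(1-2^{-j-1}),\quad A_j=Q_j\cap\{\theta^\delta>k_j\}.
\]
Let $\eta_j'$ be equal to $0$ below $k_j$, to $1$ above $k_{j+1}$, and affine in between. Let $0\le\chi_j\le1$ be supported in $Q_j$ and equal to $1$ on $Q_{j+1}$, with first and second derivatives bounded by $C4^j$. Near $z_0$ the function $s^\delta$ is bounded above and below, $W^\delta$ is bounded, and $\Theta^\delta|\omega|\ge1/C$ wherever $\eta_j''\neq0$. For $\delta\le r$, Lemma \ref{l-entropy} gives, in the new variables,
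\[
\sup_t\int\chi_j\eta_j(\theta^\delta)+\iint\big|\nabla\big(\chi_j\eta_j'(\theta^\delta)\big)\big|\le C4^j\iint_{A_j}\big(1+|U^\delta|+r|\nabla_xW^\delta|\big),
\]
where $\nabla_x$ is the original gradient. The last integrand is bounded in $L^q(Q_0)$ by a constant independent of $r$, provided that $\delta$ is small depending on $r$. For $U^\delta$ this follows from Proposition \ref{p-conv} and the choice of $z_0$. For the other term it follows from $r^{1-(n+1)/q}\le1$. So the right-hand side is at most $C4^j|A_j|^{1-1/q}$.

On $A_{j+1}$ we have $\chi_j\eta_j'=1$ and $\chi_j\eta_j\ge2^{-j}/C$. The time sections of $A_{j+1}$ therefore satisfy
\[
|A_{j+1}(t)|\le C2^j\int\chi_j\eta_j,\qquad|A_{j+1}(t)|^{1-1/n}\le C\int|\nabla(\chi_j\eta_j')|,
\]
the second by the Sobolev inequality. Consequently
\[
|A_{j+1}|\le\sup_t|A_{j+1}(t)|^{1/n}\int|A_{j+1}(t)|^{1-1/n}\,dt\le C^{j+1}|A_j|^{(1-1/q)(1+1/n)} .
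\]
The exponent is larger than one, since $q>n+1$. So there is $c_*>0$, independent of $r$ and $\delta$, such that $|A_0|\le c_*$ implies $|A_j|\to0$. Finally $|A_0|\le\frac2\eps\iint_{Q_0}|\theta^\delta-\theta_0|$, and this is less than $c_*$ if we first take $r$ small and then $\delta$ small. Thus $\theta^\delta\le\theta_0+\eps$ on $\bigcap_jQ_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-relaxed}]
Let $(\theta,m)$ be given by Proposition \ref{p-conv}, so that (c) holds. Let $\cM$ be the union of the open neighborhoods given by Proposition \ref{p-flat}, each taken relatively compact in $\cO$. Then $\Theta w=0$ a.e. outside $\cM$, and (b) follows from \eqref{e-ball2}.

In one of these neighborhoods we have $\nu\ge c^2$ and, by \eqref{e-ell1}, $\Theta^\delta\ge c$. By \eqref{e-flux}, $\nabla\theta^\delta$ is bounded there, and so is $\cF$. Write \eqref{e-scheme} as
\[
\partial_t\theta^\delta=\nabla\cdot(\cF/s^\delta)+S,\qquad S=\frac{\cF\cdot\nabla s^\delta}{(s^\delta)^2}-\frac{U^\delta}{s^\delta}\cdot\nabla\theta^\delta ,
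\]
where $S$ is bounded in $L^q$. Adding and subtracting $\Delta\theta^\delta$, we see from the De Giorgi--Nash estimate that $\theta^\delta$ is locally bounded in a H\"older norm. Each spatial derivative $g$ of $\theta^\delta$ solves $\partial_tg=\nabla\cdot(\mathsf A\nabla g+F)$, where $F$ is bounded in $L^q$ and
\[
\mathsf A=\big((\nu+\delta)\,\mathrm{Id}+\tfrac14\Theta^\delta|\omega|\,Da(\nabla\theta^\delta)\big)/s^\delta
\]
is bounded and uniformly elliptic. So $\nabla\theta^\delta$ is also locally bounded in a H\"older norm. The functions $\nu$ are uniformly Lipschitz, hence the $m^\delta$ are locally equicontinuous.

It follows that, in $\cM$, $\theta$ is locally H\"older continuous with $0<\theta<1$, and $m$ is continuous. By Proposition \ref{p-pressure}(c), $\nabla p$ is continuous in $\cM$. By \eqref{e-ball2} and \eqref{e-h}, we have $m\in h\Theta\,\cB(w)\subset\gamma^2s\Theta\,\cB(w)$ in $\cM$. This is (a).
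\end{proof}

\section{From relaxed to exact solutions}\label{s-exact}

In this section we remove the defect $m$ by adding oscillations inside $\cM$. The iteration follows the method of \cite{DS,Sz}. Since nothing is known about the stability of the solution outside $\cM$, the oscillations must leave the pressure there exactly unchanged.

\subsection{Localized waves}

If we add $(\tilde\rho,\tilde p,\sigma\tilde p,\tilde J)$ to $(\rho,p,s,J)$, the conservation laws in \eqref{e-s} and \eqref{e-rel} are preserved provided that
\begin{equation}\label{e-lin}
\sigma\partial_t\tilde p+\sigma\nabla\cdot(\tilde pv_2)-\Delta\tilde p+\nabla\cdot(\tilde\rho w)=0,\qquad\partial_t\tilde\rho+\nabla\cdot\tilde J=0 .
\end{equation}
This system has variable coefficients. We find compactly supported solutions by the counting argument for common multiples of differential operators, which goes back to Ore \cite{Or}; see also \cite[\S2.3.8]{Gr}. This is the only place where analyticity is used. For $\xi\neq0$ we write $e_\xi=(w\cdot\xi)\,\xi/|\xi|^2$.

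\begin{lemma}\label{l-waves}
For a.e. $z_0\in\cO$, there is a dense set of pairs $(\xi,j)\in\R^n\times\R^n$ with the following property. For every smooth $\chi$ supported in a small enough ball around $z_0$ and every $N\ge1$, there is a smooth solution of \eqref{e-lin}, supported in $\operatorname{supp}\chi$, such that, uniformly as $N\to\infty$,
\[
(\tilde\rho,\nabla\tilde p,\tilde J)=\chi\cos\big(N\xi\cdot(x-tj)\big)\,(1,e_\xi,j)+O(1/N),\qquad\tilde p=O(1/N).
\]
\end{lemma}

\begin{proof}
Fix a connected component of $\{x\in\Omega':w\ne0\}$. The real-analytic functions on it form an integral domain $\mathcal R$. Consider differential operators in $(t,x)$ with coefficients in $\mathcal R$, in particular
\[
Af=\sigma\partial_tf+\sigma\nabla\cdot(fv_2)-\Delta f,\qquad Bf=\nabla\cdot(w\,\partial_1f),
\]
and their formal adjoints $A^*,B^*$. On pairs of operators of order at most $k$, the map $(X',Y')\mapsto X'A^*+Y'B^*$ is $\mathcal R$-linear. It goes from a free module of rank $2\binom{k+n+1}{n+1}$ to one of rank $\binom{k+n+3}{n+1}$, so for large $k$ it is not injective. Taking adjoints, we find $(X,Y)\neq(0,0)$ with
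\[
AX+BY=0 .
\]
Replace $(\partial_t,\nabla)$ by $\zeta=(\tau,\xi)$. The principal symbols $-|\xi|^2$ of $A$ and $(w\cdot\xi)\xi_1$ of $B$ are non-zero elements of the integral domain $\mathcal R[\zeta]$. Hence $X$ and $Y$ are both non-zero and have the same order, which we again call $k$. Their principal symbols satisfy
\begin{equation}\label{e-symb}
|\xi|^2X_k(x,\zeta)=(w\cdot\xi)\,\xi_1Y_k(x,\zeta).
\end{equation}
By analyticity, $Y_k(x_0,\cdot)$ is a non-zero polynomial for a.e. $x_0$. The map $(\xi,j)\mapsto\zeta=(-\xi\cdot j,\xi)$ is open on $\{\xi\ne0\}$. So $\xi_1Y_k(x_0,\zeta)\neq0$ for a dense set of $(\xi,j)$.

Fix such a pair, and a ball around $z_0$ where $\xi_1Y_k(x,\zeta)\ne0$. Let $H$ be the periodic function with zero mean such that $H^{(k+1)}=\cos$. Define
\[
\varphi=\frac{\chi\,H(N\zeta\cdot z)}{N^{k+1}\,\xi_1Y_k(x,\zeta)},\qquad\psi=Y\varphi,
\]
\[
\tilde p=X\varphi,\qquad\tilde\rho=\partial_1\psi,\qquad\tilde J=(\partial_1\psi)\,j-(\partial_t\psi+j\cdot\nabla\psi)\,(1,0,\dots,0).
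\]
The first equation in \eqref{e-lin} is $AX\varphi+BY\varphi=0$, and the second holds identically. We have
\[
(\partial_t\psi,\nabla\psi)=\chi\cos(N\zeta\cdot z)\,\zeta/\xi_1+O(1/N).
\]
Since $\tau+j\cdot\xi=0$, this gives the expansions of $\tilde\rho$ and $\tilde J$. Those of $\tilde p$ and $\nabla\tilde p$ follow in the same way from \eqref{e-symb}.
\end{proof}

\subsection{Existence and non-uniqueness of the solution}

Let $(\bar\theta,\bar m)$ and $\cM$ be given by Theorem \ref{t-relaxed}. In $\cM$ define
\[
\theta_-=(1-\gamma)\bar\theta,\qquad\theta_+=\bar\theta+\gamma(1-\bar\theta),\qquad\Xi=(\theta-\theta_-)(\theta_+-\theta).
\]
We have $0\le\theta_-<\theta_+\le1$ and $\theta_+-\theta_-=\gamma$. We call a relaxed solution $(\theta,m)$ \emph{admissible} if it equals $(\bar\theta,\bar m)$ outside $\cM$, and if in $\cM$ the functions $\theta,\nabla p,m$ are continuous and satisfy
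\begin{equation}\label{e-adm}
\theta_-<\theta<\theta_+,\qquad m\in s\,\Xi\,\cB(w).
\end{equation}
For $\theta=\bar\theta$ we have $\Xi=\gamma^2\bar\theta(1-\bar\theta)$, so $(\bar\theta,\bar m)$ is admissible.

\begin{proposition}\label{p-perturb}
Let $(\theta,m)$ be admissible. There is a sequence of admissible relaxed solutions such that $\rho_N\rightharpoonup\rho$ in $L^2(Q)$, $s_N-s\to0$ uniformly, and
\[
\liminf_{N\to\infty}\|\rho_N-\rho\|^2_{L^2(Q)}\ge\frac1{64}\int_\cM s^2\,\Xi^2 .
\]
\end{proposition}

\begin{proof}
Fix $z_0\in\cM$ at which Lemma \ref{l-waves} applies, and evaluate all functions at $z_0$. Write $m=s\Xi\beta$ with $\beta\in\cB(w)$, and let $e$ be a point of the sphere $\partial\cB(w)$ closest to $\beta$. Since $|e|^2=e\cdot w$, we have $e=e_\xi$ for some $\xi\ne0$: take $\xi=e$ if $e\neq0$, and $\xi\perp w$ if $e=0$. Here we use $n\ge2$.

Keeping $s$ fixed, add $s\eps\,(1,e,j)$ to $(\rho,\nabla p,J)$. Then $\theta$ becomes $\theta+\eps$, while $\Xi$ and $m=\rho v_1-\theta\nabla p-J$ become
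\[
\Xi_\eps=\Xi+\eps(\theta_++\theta_--2\theta)-\eps^2,\qquad m_\eps=m+\eps\,(sv_1-\nabla p-s\theta e-sj)-s\eps^2e .
\]
Choose $j$ so that the last parenthesis equals $s(\theta_++\theta_--2\theta)\beta$. Then
\[
m_\eps=s\,\Xi_\eps\Big(\beta+\frac{\eps^2}{\Xi_\eps}(\beta-e)\Big).
\]
Let $|\eps|\le\Xi/2$. Each of the two factors of $\Xi$ is at least $\Xi$, so it loses at most half of its value. Hence $\theta_-<\theta+\eps<\theta_+$ and $\eps^2/\Xi_\eps\le\Xi\le1/4$. The vector in parentheses lies on the diameter of $\cB(w)$ issuing from $e$, at a positive distance from $e$ that is at most $\frac54|\beta-e|<|w|$. It therefore belongs to $\cB(w)$. So \eqref{e-adm} holds on the whole segment $|\eps|\le\Xi/2$.

This segment is compact, and \eqref{e-adm} is an open condition on $(z,\rho,s,\nabla p,J)$. We may thus move $(\xi,j)$ slightly, into the dense set of Lemma \ref{l-waves}. Let $E\subset\cM$ be any sufficiently small ball centered at $z_0$. Take $\chi\in C_c^\infty(E)$ with $0\le\chi\le\frac12s\Xi(z_0)$, equal to this upper bound on half of $E$. By continuity, adding the wave of Lemma \ref{l-waves} preserves \eqref{e-adm} for large $N$. By \eqref{e-lin}, the new $s$ and $p$ solve \eqref{e-s} with the new $\theta$, so the result is an admissible relaxed solution. Moreover $\tilde\rho\rightharpoonup0$ and, for $E$ small,
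\[
\lim_{N\to\infty}\int\tilde\rho^2=\frac12\int\chi^2\ge\frac1{16}(s\Xi)^2(z_0)\,|E|\ge\frac1{32}\int_Es^2\Xi^2 .
\]
By Vitali's covering theorem, finitely many disjoint balls of this kind carry half of $\int_\cM s^2\Xi^2$. We add the corresponding waves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Fix $\kappa\in(0,1)$. Starting from $(\bar\theta,\bar m)$, Proposition \ref{p-perturb} gives admissible relaxed solutions $(\theta^k,m^k)$ such that the increments $d_k=\rho^{k+1}-\rho^k$ satisfy
\begin{gather*}
\|d_k\|_{L^2(Q)}\ge\tfrac1{10}\|s^k\Xi^k\|_{L^2(\cM)},\qquad\Big|\int_Qd_kd_l\Big|\le2^{-k-l}\quad(l<k),\\
\|d_k\|_{H^{-1}(Q)}+\|s^{k+1}-s^k\|_{L^\infty}\le\kappa2^{-k}.
\end{gather*}
The $\rho^k$ are bounded in $L^2(Q)$, because $0\le\rho^k\le s^k$. The almost orthogonality of the increments then implies $\sum\|d_k\|^2_{L^2}<\infty$, and that $\rho^k$ converges in $L^2(Q)$ to some $\rho$. The $s^k$ converge as well, and they are locally bounded below by Proposition \ref{p-pressure}(b). So $\theta^k$ converges in measure to some $\theta$. By Proposition \ref{p-pressure}(a), $s^k$ and $\nabla p^k$ converge in $L^2(Q)$ to the functions $s$ and $\nabla p$ associated with $\theta$.

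Since $\|d_k\|_{L^2}\to0$, we have $s^k\Xi^k\to0$ in $L^2(\cM)$. By \eqref{e-adm}, $|m^k|\le s^k\Xi^k|w|$ in $\cM$, and $m^k=0$ a.e. elsewhere. So $m^k\to0$ in $L^2(Q)$. Passing to the limit in \eqref{e-rel}, we find that $(\theta,0)$ is a relaxed solution. Hence $\rho_1=\rho$ and $\rho_2=s-\rho$ solve \eqref{e-sys}. In addition,
\begin{equation}\label{e-final}
\theta\in\{\theta_-,\theta_+\}\ \text{ a.e. in }\cM,\qquad\theta=\bar\theta\ \text{ a.e. outside }\cM .
\end{equation}

For (i), take $\gamma=1$. Then $\theta_-=0$ and $\theta_+=1$, so $\Theta w=0$ a.e. by \eqref{e-final} and Theorem \ref{t-relaxed}(b).

For (ii), take $\gamma(t)=t$, and denote by $\bar\rho,\bar s$ the densities associated with $\bar\theta$. By \eqref{e-final} we have $|\rho-\bar\rho|\le ts+|s-\bar s|$ a.e. The functions $s,\bar s$ are strongly continuous in time and $\rho,\bar\rho$ are weakly continuous, so this inequality holds at every time. Both $s(t)$ and $\bar s(t)$ tend to $s^0$ in $L^2(\Omega)$, and (ii) follows from Theorem \ref{t-relaxed}(c).

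Finally, suppose that $\rho_1^0\rho_2^0w$ is not zero a.e. By Theorem \ref{t-relaxed}(b) and (c), $\cM$ is not empty. We have $\rho\neq\bar\rho$. Otherwise $s=\bar s$, because \eqref{e-s} is a uniquely solvable linear problem with source $\rho w$, and then $\theta=\bar\theta$, against \eqref{e-final}. On the other hand $\|\rho-\bar\rho\|_{H^{-1}(Q)}\le2\kappa$. Letting $\kappa\to0$ gives infinitely many distinct solutions.
\end{proof}

\section{Applications to pedestrian flows and porous media}\label{s-appl}

Hypothesis {\bf (H)} covers the usual desired velocities. Constant fields describe counterflows and crossing flows. In a room with obstacles one can take normalized gradients of non-constant harmonic functions, as in \cite{PT}, since these are analytic outside a closed null set. In a planar polygonal room one can also take the directions of the shortest paths to given points or segments. These fields are discontinuous along finitely many curves and analytic elsewhere.

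\begin{remark}
If $\rho_1^0\rho_2^0=0$, every weak solution attains its datum strongly. Indeed $\int\rho_i^2\le\int\rho_is$, and the latter tends to $\int\rho_i^0s^0=\int(\rho_i^0)^2$ as $t\to0$. So for segregated data the solution in Theorem \ref{t-main}(i) also has property (ii).
\end{remark}

\begin{remark}
Let $v_i=-\nabla V_i$, with $V_i$ Lipschitz, and put $\mathcal E=\int_\Omega\sigma s\log s+\rho_1V_1+\rho_2V_2$. The solutions satisfy the energy identity of the gradient flow,
\[
\mathcal E(t)+\sum_{i=1,2}\int_0^t\!\!\int_\Omega\rho_i\Big|v_i-\frac{\nabla p}{s}\Big|^2=\mathcal E(0).
\]
To see this, test the equation for $\rho_i$ with $V_i$. Then test \eqref{e-s} with $p$ for the hard law, or with $\log(s+\eps)$, $\eps\to0$, for the soft law, and add the results. Thus the construction neither creates nor destroys energy.
\end{remark}

We now consider two fluids of equal viscosity and densities $\pm1$ in a porous medium, with no surface tension. If $g$ is the unit vector of gravity, they obey
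\begin{equation}\label{e-ipm}
\partial_t\varrho+\nabla\cdot(\varrho u)=0,\qquad\nabla\cdot u=0,\qquad u=\varrho g-\nabla p,
\end{equation}
with no flux through the boundary.

\begin{corollary}\label{c-muskat}
Let $\Omega$ be as in {\bf (H)}, and let $\varrho^0:\Omega\to[-1,1]$ be measurable. Then \eqref{e-ipm} has a global weak solution with datum $\varrho^0$, with $u\in L^\infty(0,\infty;L^2(\Omega))$ and $|\varrho|=1$ a.e. In particular, the Muskat problem has a global weak solution for every measurable initial position of the two fluids.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t-main}(i) with the hard law, $v_1=g$, $v_2=-g$ and $\rho^0_{1}=(1+\varrho^0)/2$. Put $\varrho=\rho_1-\rho_2$ and $u=U=\varrho g-\nabla p$. Since $\Theta=0$, equation \eqref{e-rel} with $m=0$ reads $\partial_t\rho_1+\nabla\cdot(\rho_1u)=0$. Together with \eqref{e-s} this gives \eqref{e-ipm}.
\end{proof}

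\section{Wasserstein vs strong distances}\label{s-fine}

We end by explaining why the theory of \cite{PR} cannot be applied to \eqref{e-sys}. For the hard law, the velocities are Lipschitz functions of the density in a strong norm:
\[
\|\nabla p[\theta]-\nabla p[\theta']\|_{L^2(\Omega)}\le\|w\|_{L^\infty}\|\theta-\theta'\|_{L^2(\Omega)} .
\]
But the flux is not continuous for any Wasserstein distance. On the unit torus take $v_1=(1,0,\dots,0)$ and $v_2=0$, and let $\theta_k$ be the characteristic function of $\{\sin(2\pi kx_1)>0\}$. Then $\theta_k\rightharpoonup\frac12$ and $\nabla p=(\theta_k-\frac12)v_1$. The flux of the first population converges weakly to $\frac14v_1$, while the flux of the limit state is $\frac12v_1$. Theorem \ref{t-main} shows that, for the two laws considered here, this discontinuity does not prevent existence, although uniqueness fails. The proof uses the structure of \eqref{e-sys}, and does not answer the question of \cite{PR} for an abstract $L^1$-Lipschitz velocity.

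\begin{remark}
For a strictly convex law $p=P(s)$, Lemma \ref{l-waves} has no analogue around constant states. Take $v_1,v_2$ as above and a compactly supported perturbation of a constant state with total density $s_*$. Testing the equation for $s$ with $e^{x_2-P'(s_*)t}$ gives
\[
\iint\big(P(s)-P(s_*)-P'(s_*)(s-s_*)\big)\,e^{x_2-P'(s_*)t}=0 .
\]
So $s=s_*$, and then the perturbation of $\rho_1$ vanishes too. To our knowledge, global existence in dimension $n\geq2$ remains open for such laws. The same is true for the hard constraint $s\le1$ in a partly empty room, and for general smooth desired velocities.
\end{remark}

\end{document}
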